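# Arbitrary categoricity spectra below $\aleph_\omega$, and the universality of complete sentences of $L_{\omega_1,\omega}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve, in ZFC, Shelah's categoricity spectrum problem below $\aleph_\omega$. For every $S\subseteq\omega\setminus\{0\}$ there is a complete sentence of $L_{\omega_1,\omega}$ that is categorical in exactly the infinite cardinals other than $\aleph_m$, $m\in S$. If $S$ is infinite, the same pattern can instead be followed by failure of categoricity in all $\lambda\ge\aleph_\omega$. We also prove that for every sentence there is a complete sentence with the same number of models in every cardinality $\lambda\geq\aleph_3$. The proofs use Ext groups that are nonzero at just one cardinality.

## 1. Introduction

A *sentence* is a sentence of $L_{\omega_1,\omega}$ in a countable vocabulary. For infinite $\lambda$, let $I(\psi,\lambda)$ be the number of isomorphism types of models of $\psi$ of cardinality $\lambda$. The *categoricity spectrum* of $\psi$ is the class of $\lambda$ with $I(\psi,\lambda)=1$.

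A sentence is *complete* if it decides every sentence in its vocabulary. By the Löwenheim–Skolem theorem, an $\aleph_0$-categorical sentence without finite models is complete. The models of any sentence form an abstract elementary class (AEC) with Löwenheim–Skolem number $\aleph_0$.

Morley [Mo] proved that a countable first-order theory categorical in one uncountable cardinal is categorical in all of them. Shelah conjectured the analogue for sentences and cardinals $\ge\beth_{\omega_1}$ [Sh1]. More generally, he asked what the categoricity spectrum of an AEC can be [Sh2, Problem N.4.1].

### Previous results

*Transfer theorems.*

- If $2^{\aleph_n}<2^{\aleph_{n+1}}$ for all $n$, then a sentence categorical in every $\aleph_n$, $1\le n<\omega$, is categorical in all uncountable cardinals (Shelah [Sh1]).
- Under the weak GCH, the spectrum of an AEC with amalgamation and arbitrarily large models is empty, a finite interval, or a tail (Vasey [V]). Espíndola [E] has announced that it is an interval even without amalgamation or the weak GCH.
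- For deconstructible classes of modules, categoricity in one large cardinal gives categoricity on a tail (Trlifaj [T]), with an explicit threshold (Šaroch–Trlifaj [ŠT]).
- A recent preprint [O1] obtains eventual categoricity for all AECs in ZFC, with no explicit threshold. Its companion [O2] refutes the conjectured threshold for AECs under CH.

*Counterexamples to transfer.* For each $\alpha<\omega_1$, a disjunction going back to Morley gives an incomplete sentence categorical exactly above $\beth_\alpha$ (see [Sh2, N.4]). The examples of Hart and Shelah [HS], as analysed by Baldwin and Kolesnikov [BK], have spectrum $\{\aleph_0,\dots,\aleph_n\}$. These spectra are intervals. We know of no earlier sentence whose spectrum is not an interval, and of no earlier complete sentence that is categorical in $\aleph_2$ but not in $\aleph_1$.

*Complete sentences.* Reproducing the behaviour of an incomplete sentence by a complete one has required special constructions. Baumgartner [B] showed that complete sentences have Hanf number $\beth_{\omega_1}$. Hjorth [H] found, for each $\alpha<\omega_1$, a complete sentence whose largest models have size $\aleph_\alpha$. Sinapova and Souldatos [SS] record the open problem of finding a complete sentence whose model sizes are bounded but have no maximum.

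### New results

All our results are theorems of ZFC. The first says that below $\aleph_\omega$ the categoricity spectrum is entirely arbitrary, even for eventually categorical sentences.

**Theorem A.** *For every $S\subseteq\omega$ there is a sentence $\psi$, complete if $0\notin S$, such that*
$$
I(\psi,\lambda)=\begin{cases}2^\lambda&\text{if }\lambda=\aleph_m\text{ for some }m\in S,\\ 1&\text{for all other infinite }\lambda.\end{cases}
$$

For example, some complete sentence is categorical in every infinite cardinal except $\aleph_1$. Another alternates infinitely often between one model and the maximal number. In particular, amalgamation cannot be omitted from Vasey's theorem, and the classification announced in [E] does not hold.

The second theorem shows that categoricity in infinitely many $\aleph_n$ need not transfer to any larger cardinal.

**Theorem B.** *For every infinite $S\subseteq\omega$ there is a sentence $\psi$, complete if $0\notin S$, such that $I(\psi,\lambda)$ is as in Theorem A for $\lambda<\aleph_\omega$, and $I(\psi,\lambda)=2^{\aleph_0}$ for all $\lambda\ge\aleph_\omega$.*

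By Shelah's theorem, some hypothesis on $S$ is needed here.

The third theorem says that completeness, and even categoricity in $\aleph_0,\dots,\aleph_n$, places no restriction on the number of models in large cardinals.

**Theorem C.** *Let $\theta$ be any sentence.*

1. *For each $n\ge2$ there is a complete sentence $\psi$, categorical in $\aleph_0,\dots,\aleph_{n-2}$, with $I(\psi,\lambda)=I(\theta,\lambda)$ for all $\lambda\ge\aleph_{2n-1}$.*
2. *For each finite $F\subseteq\omega$ containing $0$ there is a complete sentence $\psi$, categorical in $\aleph_m$ ($m<\omega$) exactly when $m\in F$, with $I(\psi,\lambda)=I(\theta,\lambda)$ for all $\lambda\ge\aleph_\omega$.*

**Corollary D.**

1. *For $F$ as above and $\omega\le\alpha<\omega_1$, some complete sentence has categoricity spectrum $\{\aleph_m:m\in F\}\cup\{\lambda:\lambda>\beth_\alpha\}$.*
2. *For any fixed $n$, Shelah's conjecture for $L_{\omega_1,\omega}$ is equivalent to its restriction to complete sentences categorical in $\aleph_0,\dots,\aleph_n$. Its threshold $\beth_{\omega_1}$ cannot be lowered even for these sentences.*
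3. *For every sentence with an infinite model, some complete sentence has models in exactly the same infinite cardinalities. In particular, some complete sentence has models in every $\aleph_n$ but none in $\aleph_\omega$.*

Part 3 solves the problem from [SS] mentioned above. We do not decide Shelah's conjecture at $\beth_{\omega_1}$ itself.

### Method

In [T], a nonzero $\operatorname{Ext}^1$ destroys categoricity in all large regular cardinals, because a nonsplit extension of modules stays nonsplit when a direct summand is added. We use extensions that cannot be enlarged in this way.

Section 2 constructs inverse systems, indexed by the finite subsets of an infinite set $X$, whose $n$-th derived limit is nonzero exactly when $|X|=\aleph_{n-1}$. The model for this is the cohomology of locally finite groups with free coefficients, as in Holt's conjectures (see [KT]). Section 3 turns cohomology classes into models by means of torsors, an idea taken from [HS]. Section 4 deduces Theorems A and B. Section 5 stores an arbitrary structure in a cohomology class and enforces its axioms by a cup product.

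## 2. Cohomology concentrated at one cardinal

Vector spaces are over $k=\mathbb F_2$, so there are no signs. Fix an infinite set $X$. The letters $u,v,s$ denote finite, possibly empty, subsets of $X$.

A *system* $A$ of sets, groups or vector spaces consists of objects $A(u)$ and functorial restriction maps $A(v)\to A(u)$, $a\mapsto a|u$, for $u\subseteq v$. Its inverse limit is $\lim A$. Direct sums and tensor products are formed separately at each $u$. We also write $k$ for the constant system.

Let $A$ be a system of vector spaces and let $Y\subseteq X$. An *$n$-cochain* $c\in C^n(Y,A)$ assigns an element $c(u_0,\dots,u_n)\in A(u_0)$ to each chain $u_0\subseteq\dots\subseteq u_n$ of finite subsets of $Y$. We require the value to be $0$ whenever two consecutive terms are equal. Put $C^{-1}=0$ and
$$
dc(u_0,\dots,u_{n+1})=c(u_1,\dots,u_{n+1})|u_0+\sum_{i=1}^{n+1}c(u_0,\dots,\widehat{u_i},\dots,u_{n+1}).
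$$
Write $Z^n(Y,A)$ for the cocycles and $H^n(Y,A)$ for the cohomology. This is the standard complex for derived limits: $H^n(X,A)=\operatorname{Ext}^n(k,A)$ in the category of systems. We need only the following immediate facts.

- $H^0(X,A)=\lim A$, and short exact sequences of systems give long exact sequences in cohomology.
- Cochains restrict to smaller sets $Y$ and extend by zero to larger ones.
- $C^n(X,A)=\lim_uC^n(u,A)$, and likewise for cocycles.
- $C^n(u,A)=0$ if $n>|u|$.

The cup product of $a\in C^p(Y,A)$ and $b\in C^q(Y,B)$ is the cochain in $C^{p+q}(Y,A\otimes B)$ given by
$$
(a\smile b)(u_0,\dots,u_{p+q})=a(u_0,\dots,u_p)\otimes\bigl(b(u_p,\dots,u_{p+q})|u_0\bigr).
$$
It is associative and satisfies $d(a\smile b)=da\smile b+a\smile db$.

**Lemma 2.1.** *Let $n\ge1$, and let $Y$ be the union of a continuous increasing chain of sets $Y_\alpha$ with $H^{n-1}(Y_\alpha,A)=0$. If $z\in Z^n(Y,A)$ is a coboundary on every $Y_\alpha$, then it is a coboundary on $Y$.*

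*Proof.* We choose cochains $b_\alpha$ on $Y_\alpha$, each extending the earlier ones, with $db_\alpha=z$ on $Y_\alpha$. Start with any suitable $b_0$, and take unions at limits.

Given $b_\alpha$, choose $b$ with $db=z$ on $Y_{\alpha+1}$. On $Y_\alpha$ the cochain $b+b_\alpha$ is a cocycle, so it equals $dh$ for some $h$. Extend $h$ by zero and put $b_{\alpha+1}=b+dh$. The union of all the $b_\alpha$ has coboundary $z$. ∎

The next lemma is a case of Goblot's theorem [G].

**Lemma 2.2.** *If $n\ge1$ and $|Y|<\aleph_{n-1}$, then $H^n(Y,A)=0$.*

*Proof.* We use induction on $|Y|$, for all $n$ at once. If $Y$ is finite, a cocycle $z$ is the coboundary of $(u_0,\dots,u_{n-1})\mapsto z(u_0,\dots,u_{n-1},Y)$.

If $Y$ is infinite, then $n\ge2$ and $|Y|\le\aleph_{n-2}$. Write $Y$ as a continuous increasing union of sets of smaller cardinality. By induction, $H^{n-1}$ and $H^n$ vanish on these sets, so Lemma 2.1 applies. ∎

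Let $P(u)$ be the vector space with basis $\{[s]:u\subseteq s\subseteq X,\ s\text{ finite}\}$. The restriction maps are the inclusions $P(v)\subseteq P(u)$. With $P$ as a tensor factor, cohomology also vanishes for *large* sets.

**Lemma 2.3.** *If $n\ge0$, $Y\subseteq X$ and $|Y|\ge\aleph_n$, then $H^n(Y,P\otimes A)=0$ for every system of vector spaces $A$.*

*Proof.* We have a decomposition of systems $P\otimes A=\bigoplus_sA_s$, where $A_s(u)=[s]\otimes A(u)$ if $u\subseteq s$, and $A_s(u)=0$ otherwise. We use induction on $n$.

Let $c$ be a $0$-cocycle on $Y$, with components $c_s$. Given $s$, choose $y\in Y\setminus s$. Then $c_s(u)=c_s(u\cup\{y\})|u=0$ for every finite $u\subseteq Y$. Hence $c=0$.

Now let $n\ge1$ and $z\in Z^n(Y,P\otimes A)$. Write $Y$ as a continuous increasing union of sets $Y_\alpha$ with $\aleph_{n-1}\le|Y_\alpha|<|Y|$. By the induction hypothesis and Lemma 2.1, it suffices to show that $z$ is a coboundary on each $Y_\alpha$.

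Fix $\alpha$. Let $\Sigma$ be the set of $s$ such that $z_s$ is nonzero on some chain in $Y_\alpha$. Each value of $z$ has finitely many nonzero components, so $|\bigcup\Sigma|\le|Y_\alpha|$. We can therefore choose $y\in Y\setminus\bigcup\Sigma$.

Let $z'$ be the projection of $z$ to $\bigoplus_{s\in\Sigma}A_s$. It is a cocycle on $Y$ and agrees with $z$ on $Y_\alpha$. Write $u^+=u\cup\{y\}$ and define
$$
h(u_0,\dots,u_{n-1})=\sum_{i=0}^{n-1}z'(u_0,\dots,u_i,u_i^+,\dots,u_{n-1}^+).
$$
This vanishes when two consecutive $u_j$ are equal, so it is a cochain. Adding the equations $dz'(u_0,\dots,u_i,u_i^+,\dots,u_n^+)=0$ for $0\le i\le n$ gives the usual prism identity
$$
dh(u_0,\dots,u_n)=z'(u_0,\dots,u_n)+z'(u_0^+,\dots,u_n^+)|u_0 .
$$
The last term is zero, since $A_s(u_0^+)=0$ for all $s\in\Sigma$. Thus $z=dh$ on $Y_\alpha$. ∎

Let $K$ be the kernel of the surjection $P\to k$ that sends each $[s]$ to $1$. Define $\iota\in C^0(X,P)$ by $\iota(u)=[u]$, and put $e=d\iota$. Then $e(u_0,u_1)=[u_0]+[u_1]$, so $e\in Z^1(X,K)$. Write $K^n$ for the $n$-th tensor power of $K$, and $e^n\in Z^n(X,K^n)$ for the $n$-th cup power of $e$. These cocycles are invariant under all permutations of $X$.

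**Proposition 2.4.** *Let $n\geq1$ and let $A$ be a system of vector spaces.*

*(a) The map $\lim A\to H^n(X,K^n\otimes A)$, $c\mapsto[e^n\smile c]$, is injective if $|X|\ge\aleph_{n-1}$ and bijective if $|X|\ge\aleph_n$.*

*(b) If $|X|\ge\aleph_{n-1}$, then $H^{n-1}(X,K^n\otimes A)=0$.*

*(c) If $\lim A\ne0$, then $H^n(X,P\otimes K^n\otimes A)\ne0$ exactly when $|X|=\aleph_{n-1}$.*

*Proof.* For any system $B$, consider the exact sequence $0\to K\otimes B\to P\otimes B\to B\to0$. A cocycle $z$ with coefficients in $B$ lifts to $\iota\smile z$, whose coboundary is $e\smile z$. So the sequence
$$
H^j(X,P\otimes B)\to H^j(X,B)\xrightarrow{\,e\smile\,}H^{j+1}(X,K\otimes B)\to H^{j+1}(X,P\otimes B)\tag{1}
$$
is exact. By Lemma 2.3, its middle map is injective if $|X|\ge\aleph_j$ and bijective if $|X|\ge\aleph_{j+1}$. Composing these maps for $B=K^j\otimes A$, $0\le j<n$, proves (a).

For (b), the same maps give $H^{n-1}(X,K^n\otimes A)\cong H^0(X,K\otimes A)$. The right side is a subspace of $H^0(X,P\otimes A)=0$.

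For (c), the group vanishes by Lemma 2.2 if $|X|<\aleph_{n-1}$, and by Lemma 2.3 if $|X|>\aleph_{n-1}$. Suppose $|X|=\aleph_{n-1}$, and take $j=n$ and $B=K^n\otimes A$ in (1). The second term is nonzero by (a), and the third is zero by Lemma 2.2. Hence the first term is nonzero. ∎

The nonvanishing at $\aleph_{n-1}$ recovers, for these directed sets, Mitchell's computation of cohomological dimension [Mi]. For us it matters equally that the group in (c) vanishes again above $\aleph_{n-1}$.

## 3. From cohomology to sentences

Let $\varphi$ be a sentence without finite models. For $M\models\varphi$ with universe $X$, let $\mathrm{HF}(M)$ be the structure consisting of $M$, the hereditarily finite sets over the urelements $X$, and membership.

The structures isomorphic to some $\mathrm{HF}(M)$ are the models of one sentence. It says that the urelements have no members and satisfy $\varphi$, that sets are extensional, that $\emptyset$ and all sets $a\cup\{b\}$ exist, and that every element is obtained from urelements and $\emptyset$ in finitely many such steps. Isomorphisms $\mathrm{HF}(M)\to\mathrm{HF}(M')$ correspond bijectively to isomorphisms $M\to M'$.

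**Definition 3.1.** A *gauge datum over $\varphi$* assigns to each $M\models\varphi$ a system of groups $\Gamma$ and a system of sets $\mathcal Z$ on the universe of $M$, with actions of $\Gamma(u)$ on $\mathcal Z(u)$ that commute with restriction. We require:

- **(G1)** The sets $\Gamma(u)$ and $\mathcal Z(u)$ are subsets of $\mathrm{HF}(M)$. These sets, the group operations, the actions and the restriction maps are defined in $\mathrm{HF}(M)$, uniformly in their indices, by $L_{\omega_1,\omega}$-formulas that do not depend on $M$.
- **(G2)** For every $u$, each compatible family $(g_v)_{v\subsetneq u}$ with $g_v\in\Gamma(v)$ consists of the restrictions of some $g\in\Gamma(u)$.

Let $\mathcal O(M)$ be the set of orbits of $\lim\Gamma$ on $\lim\mathcal Z$.

By (G1), an isomorphism $M\to M'$ induces a bijection $\mathcal O(M)\to\mathcal O(M')$. So we may speak of isomorphisms of pairs $(M,o)$ with $o\in\mathcal O(M)$. The product of two gauge data over $\varphi$ is again a gauge datum, and its orbit set is the product of their orbit sets.

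**Proposition 3.2.** *For every gauge datum over $\varphi$ there is a sentence $\psi$, without finite models, such that $I(\psi,\lambda)$ is the number of isomorphism types of pairs $(M,o)$ with $M\models\varphi$, $|M|=\lambda$ and $o\in\mathcal O(M)$.*

*Proof.* A model of $\psi$ consists of some $\mathrm{HF}(M)$ and one more sort, partitioned into nonempty sets $T(u)$. It carries:

- a simply transitive action of $\Gamma(u)$ on $T(u)$, for each $u$;
- functorial, equivariant restriction maps $T(v)\to T(u)$ for $u\subseteq v$;
- equivariant maps $\zeta:T(u)\to\mathcal Z(u)$ that commute with restriction.

By (G1), this is expressible by a sentence. Such a model has cardinality $|M|$.

We first show that $\lim T\neq\emptyset$, choosing compatible $t_u\in T(u)$ by induction on $|u|$. Suppose $t_v$ has been chosen for all $v\subsetneq u$, and take any $t\in T(u)$. There are unique $g_v\in\Gamma(v)$ with $t_v=g_v\cdot(t|v)$, and by uniqueness they are compatible. Extend them to $g\in\Gamma(u)$ by (G2), and put $t_u=g\cdot t$.

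The group $\lim\Gamma$ acts simply transitively on $\lim T$. Hence $\zeta(\lim T)$ is a single orbit $o\in\mathcal O(M)$. Isomorphic models give isomorphic pairs $(M,o)$.

Conversely, let $\pi:(M,o)\to(M',o')$ be an isomorphism between the pairs of two models. Choose $t\in\lim T$ and $t'\in\lim T'$ with $\pi(\zeta(t))=\zeta'(t')$. Then $g\cdot t_u\mapsto\pi(g)\cdot t'_{\pi(u)}$ extends $\pi$ to an isomorphism of the models.

Finally, every pair $(M,o)$ occurs. Choose $z\in o$, and put $T=\Gamma$ and $\zeta(g)=g\cdot z_u$ for $g\in\Gamma(u)$. ∎

**Remark 3.3.** Conditions (G1) and (G2) hold for all the data below, for the following reasons.

For (G1), each coefficient space lies in a vector space with an explicit basis contained in $\mathrm{HF}(M)$. We code a vector by its finite support. A cochain on a finite set $u$ is then a finite function. Membership in $K^n$, restriction, $d$, $\smile$ and $e$ are all given by finite computations, so they are definable in $\mathrm{HF}(M)$. For a fixed $S\subseteq\omega$, the condition $m\in S$ is a countable disjunction.

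Condition (G2) concerns only the underlying system of sets, and it is preserved by products. It holds for a constant system, because a nonempty compatible family is determined by its member at $\emptyset$. It also holds for $u\mapsto C^n(u,A)$: a compatible family prescribes values on the chains whose last term is a proper subset of $u$, and we extend by zero.

## 4. Proofs of Theorems A and B

In this section $\varphi$ says that $X$ is an infinite set with no further structure.

**Proof of Theorem A.** For $p\in X^2$, let $E_p(u)=k$ if $p\in u^2$, and $E_p(u)=0$ otherwise. Restriction between two nonzero terms is the identity, so $\lim E_p=k$. Put $Q_{m,p}=P\otimes K^{m+1}\otimes E_p$ and
$$
\Gamma(u)=\prod_{m\in S,\ p\in X^2}C^m(u,Q_{m,p}),\qquad
\mathcal Z(u)=\prod_{m\in S,\ p\in X^2}Z^{m+1}(u,Q_{m,p}).
$$
The action is $a\cdot z=z+da$ in each coordinate. A factor vanishes unless $m\le|u|$ and $p\in u^2$, so these are in effect finite products. We obtain a gauge datum with orbit set
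$$
\mathcal O_S(X)=\prod_{m\in S,\ p\in X^2}H^{m+1}(X,Q_{m,p}).
$$
Let $\psi$ be the sentence given by Proposition 3.2, and let $\lambda=|X|$. By Proposition 2.4(c), the factor indexed by $(m,p)$ is nonzero exactly when $\lambda=\aleph_m$.

If $\lambda\notin\{\aleph_m:m\in S\}$, then $\mathcal O_S(X)$ is a singleton, and $I(\psi,\lambda)=1$.

Suppose $\lambda=\aleph_m$ with $m\in S$. Then $o\mapsto\{p:o_{m,p}\ne0\}$ maps $\mathcal O_S(X)$ onto the set of all binary relations on $X$, and it commutes with permutations of $X$. There are $2^\lambda$ isomorphism types of such relations. Hence $I(\psi,\lambda)$ has its largest possible value, $2^\lambda$.

If $0\notin S$, then $\psi$ is $\aleph_0$-categorical and therefore complete. ∎

**Proof of Theorem B.** Let $k^{(S)}$ be the space of finitely supported functions $S\to k$. Define a second gauge datum by
$$
\Gamma'(u)=k^{(S)}\times\prod_{m\in S}C^m(u,K^{m+1}),\qquad
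\mathcal Z'(u)=\prod_{m\in S}Z^{m+1}(u,K^{m+1}),
$$
where $(\varepsilon,a)$ acts by $z_m\mapsto z_m+da_m+\varepsilon_me^{m+1}$. Its orbit set is
$$
\mathcal O'(X)=\Bigl(\prod_{m\in S}H^{m+1}(X,K^{m+1})\Bigr)\Big/\bigoplus_{m\in S}k\cdot[e^{m+1}].
$$
The $m$-th factor is zero if $|X|<\aleph_m$, by Lemma 2.2. If $|X|>\aleph_m$, it is one-dimensional with basis $[e^{m+1}]$, by Proposition 2.4(a).

If $|X|=\aleph_j$ with $j\in\omega\setminus S$, only the finitely many factors with $m<j$ are nonzero, and the quotient kills them. So $\mathcal O'(X)$ is a singleton.

If $|X|\ge\aleph_\omega$, then $\mathcal O'(X)\cong k^S/k^{(S)}$. This set has cardinality $2^{\aleph_0}$, since $S$ is infinite. Permutations of $X$ act trivially on it, since they fix each $e^{m+1}$.

Apply Proposition 3.2 to the product datum, whose orbit set is $\mathcal O_S(X)\times\mathcal O'(X)$. In the two cases just considered, $\mathcal O_S(X)$ is a singleton, so we get $1$ and $2^{\aleph_0}$ models respectively. At $\aleph_m$ with $m\in S$, the set $\mathcal O'(X)$ is nonempty, and the first factor gives $2^{\aleph_m}$ models. Completeness follows as before. ∎

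## 5. Proof of Theorem C

Fix a sentence $\theta$. We first describe its models as the solutions of a quadratic equation. We then impose that equation on cohomology classes, where it has no effect in small cardinalities.

### 5.1. Skolemizing without changing the number of models

**Lemma 5.1.** *There are a sentence $\varphi$ and a countable universal first-order theory $U$ such that:*

- *$\varphi$ has no finite models and is categorical in every infinite cardinal;*
- *the vocabulary of $U$ extends that of $\varphi$ by relation symbols and one unary function symbol $f$;*
- *$I(\varphi\wedge\bigwedge U,\lambda)=I(\theta,\lambda)$ for every infinite $\lambda$.*

*Proof.* We may assume that $\theta$ is relational and is built using $\neg$, $\exists$ and disjunctions indexed by $\omega$. Consider structures with universe $N=D\sqcup\omega$, where $D$ is infinite and each natural number is named by a constant. The symbols of $\theta$ are interpreted on $D$.

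For each subformula $\chi(\bar x)$ of $\theta$, add a relation $R_\chi$ on $D$. If $\chi=\bigvee_i\chi_i$, also add a relation $R'_\chi(\bar x,y)$, with $\bar x$ in $D$ and $y$ in $\omega$. Take axioms confining all relations to these sorts, the axiom $R_\theta$, and the following axioms for all $\bar x$ in $D$:

- $R_\chi\leftrightarrow\chi$ for atomic $\chi$, and $R_{\neg\chi}\leftrightarrow\neg R_\chi$;
- $R_{\exists y\chi}(\bar x)\leftrightarrow\exists y\,R_\chi(\bar x,y)$;
- for $\chi=\bigvee_i\chi_i$, the axiom $R_\chi(\bar x)\leftrightarrow\exists y\,R'_\chi(\bar x,y)$, and for each $i$ the axiom $R'_\chi(\bar x,i)\leftrightarrow R_{\chi_i}(\bar x)$.

A structure on $D$ has an expansion satisfying these axioms exactly when it satisfies $\theta$, and the expansion is then unique. The axioms are equivalent to a set $U_0$ of universal sentences together with countably many sentences
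$$
\forall\bar x\in D\ \exists y\in N\ \rho_j(\bar x,y)\qquad(j\in J),
$$
with $\rho_j$ quantifier-free. Write $N_{j,\bar x}=\{y\in N:\rho_j(\bar x,y)\}$. We must express $N_{j,\bar x}\neq\emptyset$ universally, without singling out a witness.

Let $G$ be the free group on the set $N\times N$. A model of $\varphi$ consists of $N=D\sqcup\omega$, without the relations above, and of further disjoint nonempty sets $T_{j,\bar x}$, each with a simply transitive action of $G$. Its vocabulary has the numerals and relation symbols for $D$, for "$t\in T_{j,\bar x}$", and for "$t'=(y,y')\cdot t$". Freeness and transitivity are expressed by countable conjunctions and disjunctions over words. A model of $\varphi$ is determined up to isomorphism by $|D|$, and has cardinality $|D|$.

Given the relations on $N$, let $G$ act on $N_{j,\bar x}$ as follows. The generator $(y,y')$ interchanges $y$ and $y'$ if both lie in $N_{j,\bar x}$, and acts as the identity otherwise. If $N_{j,\bar x}$ is nonempty, this action is transitive.

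Let $U$ consist of $U_0$, the statement that $f$ is the identity on $N$, and the statements
$$
f(t)\in N_{j,\bar x},\qquad f\bigl((y,y')\cdot t\bigr)=(y,y')\cdot f(t)\qquad(t\in T_{j,\bar x},\ y,y'\in N).
$$
These are universal first-order statements. They say that $f$ restricts to a $G$-map $T_{j,\bar x}\to N_{j,\bar x}$.

Such a map exists exactly when $N_{j,\bar x}\ne\emptyset$. If $f$ and $f'$ are two such maps, both are onto, so there are $t,t'$ with $f(t)=f'(t')$. Then $gt\mapsto gt'$ is an isomorphism of $G$-sets carrying $f$ to $f'$. Hence each model of $\theta$ on $D$ extends to a model of $\varphi\wedge\bigwedge U$, uniquely up to isomorphism over $D$. Every model of $\varphi\wedge\bigwedge U$ arises in this way. ∎

### 5.2. A quadratic equation

Fix $\varphi$ and $U$ as in Lemma 5.1. List the new relation symbols of $U$ as $R_0,R_1,\dots$, with arities $r_0,r_1,\dots$. By adding universally quantified variables, we may assume that $f$ and the $R_i$ are applied only to variables in the axioms of $U$.

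Let $M\models\varphi$ have universe $X$. Consider the tuples
$$
\bigl(f:u\to X,\ (R_i\subseteq u^{r_i})_{i<|u|}\bigr).
$$
Let $W(u)$ be the set of those tuples that satisfy, for all assignments of the variables in $u$, every axiom of $U$ that mentions no $R_i$ with $i\geq|u|$. Restricting the data, and forgetting the surplus relations, makes $W$ a system of sets. It is uniformly $L_{\omega_1,\omega}$-definable in $\mathrm{HF}(M)$. Every instance of an axiom is tested at some $u$, so
$$
\lim W\ \text{ is the set of expansions of }M\text{ to models of }U.\tag{2}
$$

Let $A(u)$ be the vector space with basis $W(u)$, with restriction maps extended linearly. Let $\sigma:A\to k$ be the sum of the coefficients. Let $\Delta(u)\subseteq A(u)\otimes A(u)$ be spanned by the tensors $\xi\otimes\xi$ with $\xi\in W(u)$. Then $\Delta$ is a subsystem of $A\otimes A$. Put
$$
B=\bigl((A\otimes A)/\Delta\bigr)\oplus k,\qquad b_0=(0,1)\in\lim B,
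$$
and define a map of systems $\beta:A\otimes A\to B$ by
$$
\beta(a\otimes a')=\bigl(a\otimes a'+\Delta,\ \sigma(a)\sigma(a')\bigr).
$$

For $a\in A(u)$, we have $a\otimes a\in\Delta(u)$ exactly when the support of $a$ has at most one element. So $\beta(a\otimes a)=(0,1)$ exactly when $a$ is a basis vector. Therefore
$$
\lim W=\{c\in\lim A:\ \beta(c\otimes c)=b_0\}.\tag{3}
$$

### 5.3. The equation in cohomology

Fix $n\ge2$. Put
$$
L=K^n\otimes A,\qquad L'=K^{2n}\otimes B,\qquad \eta=e^{2n}\smile b_0\in Z^{2n}(X,L').
$$
There is a map of systems $L\otimes L\to L'$ given by
$$
(\kappa\otimes a)\otimes(\kappa'\otimes a')\mapsto\kappa\otimes\kappa'\otimes\beta(a\otimes a').
$$
For cochains $a,a'$ with coefficients in $L$, let $a*a'$ be the image of $a\smile a'$ under this map. The operation $*$ is bilinear and satisfies $d(a*a')=da*a'+a*da'$.

For $Y\subseteq X$, define
$$
\begin{aligned}
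\mathcal Z(Y)&=\{(z,w)\in Z^n(Y,L)\times C^{2n-1}(Y,L'):\ dw=z*z+\eta\},\\
\Gamma(Y)&=C^{n-1}(Y,L)\times C^{2n-2}(Y,L').
\end{aligned}
$$
Give $\Gamma(Y)$ the multiplication
$$
(a',b')(a,b)=(a+a',\ b+b'+a*a').
$$
Since $*$ is bilinear, this is a group of Heisenberg type. Its identity is $(0,0)$, and $(a,b)^{-1}=(a,b+a*a)$. Define
$$
(a,b)\cdot(z,w)=(z+da,\ \ w+a*z+z*a+a*da+db).\tag{4}
$$

We check that (4) is an action on $\mathcal Z(Y)$. Since $dz=0$, the coboundary of the second coordinate is
$$
z*z+\eta+da*z+z*da+da*da=(z+da)*(z+da)+\eta.
$$
So the right side of (4) lies in $\mathcal Z(Y)$.

Next, compare applying $(a,b)$ and then $(a',b')$ with applying their product. The first coordinates agree. The second coordinates differ by
$$
da*a'+a*da'+d(a*a')=0.
$$

Taking $Y=u$ finite, we obtain a gauge datum over $\varphi$, by Remark 3.3. Its limits are $\Gamma(X)$ and $\mathcal Z(X)$. Call its orbit set $\mathcal O_\theta(M)$.

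**Proposition 5.2.**

*(a) If $|X|\le\aleph_{n-2}$, then $\mathcal O_\theta(M)$ is a singleton.*

*(b) If $|X|\ge\aleph_{2n-1}$, there is a bijection $\mathcal O_\theta(M)\to\lim W$ that commutes with isomorphisms of $M$.*

*Proof.* (a) By Lemma 2.2, all cohomology on $X$ vanishes in degrees $\ge n$. In particular $\eta=dw_0$ for some $w_0$, and $(0,w_0)\in\mathcal Z(X)$.

Let $(z,w)\in\mathcal Z(X)$, and write $z=da$. Then $(a,0)$ moves $(z,w)$ to a pair $(0,w')$. The cochain $w'+w_0$ is a cocycle of degree $2n-1$, so it equals $db$ for some $b$. Now $(0,b)$ moves $(0,w')$ to $(0,w_0)$.

(b) Let $(z,w)\in\mathcal Z(X)$. Since $|X|\ge\aleph_n$, Proposition 2.4(a) gives a unique $c\in\lim A$ with $[z]=[e^n\smile c]$. By (4), $c$ depends only on the orbit of $(z,w)$. This defines a map $\mathcal O_\theta(M)\to\lim A$. It commutes with isomorphisms because $e$ is invariant. We show that it is injective with image $\lim W$.

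Every orbit mapped to $c$ contains a pair of the form $(e^n\smile c,w)$. Since $c$ is compatible with restriction, the definition of the cup product gives
$$
(e^n\smile c)*(e^n\smile c)=e^{2n}\smile\beta(c\otimes c).
$$
Hence $(e^n\smile c,w)$ lies in $\mathcal Z(X)$ exactly when
$$
dw=e^{2n}\smile\bigl(\beta(c\otimes c)+b_0\bigr).\tag{5}
$$

Apply the injectivity in Proposition 2.4(a), with $2n$ and $B$ in place of $n$ and $A$. It shows that (5) has a solution $w$ exactly when $\beta(c\otimes c)=b_0$. By (3), the image of our map is $\lim W$.

Two solutions of (5) differ by an element of $Z^{2n-1}(X,K^{2n}\otimes B)$. By Proposition 2.4(b), this element is a coboundary $db$. So the two pairs are related by $(0,b)$, and the map is injective. ∎

**Proof of Theorem C.** For part 1, let $\psi$ be the sentence that Proposition 3.2 assigns to this gauge datum. The sentence $\varphi$ is categorical in every infinite cardinal. By Proposition 5.2(a), $\psi$ is therefore categorical in $\aleph_0,\dots,\aleph_{n-2}$. In particular, $\psi$ is complete.

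Let $\lambda\ge\aleph_{2n-1}$. By Proposition 5.2(b) and (2), the isomorphism types of pairs $(M,o)$ of size $\lambda$ correspond to those of models of $\varphi\wedge\bigwedge U$ of size $\lambda$. Lemma 5.1 now gives $I(\psi,\lambda)=I(\theta,\lambda)$.

For part 2, take $n=\max F+2$ and $S=\omega\setminus F$. The datum from the proof of Theorem A depends only on the universe $X$, so it is also a gauge datum over our present $\varphi$. Let $\psi$ be the sentence of the product datum, whose orbit set is $\mathcal O_\theta(M)\times\mathcal O_S(X)$.

At $\aleph_m$ with $m\in F$, both factors are singletons, so $\psi$ is categorical there. As $0\in F$, it is complete. At $\aleph_m$ with $m\in S$, there are no models if the first factor is empty, and $2^{\aleph_m}$ models otherwise. At $\lambda\ge\aleph_\omega$, the second factor is a singleton, so $I(\psi,\lambda)=I(\theta,\lambda)$ as in part 1. ∎

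**Proof of Corollary D.** For part 1, apply Theorem C(2) to Morley's sentence that is categorical exactly above $\beth_\alpha$.

For part 2, Theorem C(1) turns any counterexample to the conjecture into a complete counterexample that is categorical in $\aleph_0,\dots,\aleph_n$. Part 1, with $F=\{0,\dots,n\}$, rules out every smaller threshold.

For part 3, suppose first that $\theta$ has a model of size $\aleph_3$, and apply Theorem C(1) with $n=2$. The two sentences have models in the same cardinals $\geq\aleph_3$. By the Löwenheim–Skolem theorem, both have models in all smaller infinite cardinals. If $\theta$ has no model of size $\aleph_3$, its largest models have size $\aleph_0$, $\aleph_1$ or $\aleph_2$, and Hjorth's theorem [H] supplies the complete sentence. For the last assertion, take $\theta=\bigvee_m\theta_m$, where the largest models of $\theta_m$ have size $\aleph_m$. ∎
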